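\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=1in]{geometry}

\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{coralph}[thmalph]{Corollary}
\newtheorem*{thmcite}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\dd}{\mathsf d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\Rk}{\mathrm{R}(k,\kappa)}
\newcommand{\inn}[1]{\langle #1\rangle}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sn}{sn}
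\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\Lip}{Lip}

\title[Collapse and Intermediate Ricci Curvature]{Does Collapse Preserve Lower Bounds on Intermediate Ricci Curvature?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The base of a Riemannian submersion inherits a lower bound on the $k^{\text{th}}$-intermediate Ricci curvature when its dimension exceeds $k$. El-Hasan, Phelan, and Wilhelm showed that this restriction on the dimension is necessary. We prove that the same threshold governs arbitrary Gromov--Hausdorff collapse.

Let $X$ be a limit of complete $n$-manifolds with $\ric_k\geq k\kappa$, and let $b$ be its rectifiable dimension. If $b>k$, then $X$, equipped with its $b$-dimensional Hausdorff measure, is a noncollapsed $\RCD((b-1)\kappa,b)$ space. In particular, its Hausdorff dimension is $b$, all of its tangent cones are metric cones, and it has an open dense subset that is a manifold. The condition $b>k$ is optimal.

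The proof also gives a synthetic lower bound on $\ric_k$ that is stable under collapse and passes to quotients by compact group actions.
\end{abstract}

\maketitle

\section{Introduction}

A lower bound on sectional curvature passes to the base of a Riemannian submersion, and it also passes to a collapsed Gromov--Hausdorff limit. For Ricci curvature both statements are false. Pro and Wilhelm gave counterexamples for submersions in \cite{ProW}. A collapsed limit retains a Ricci bound only with respect to an auxiliary measure, and its geometry can be wild. Its tangent cones need not be metric cones (\cite{CC}), its Hausdorff dimension need not be an integer (\cite{PanW}), and it need not have a single manifold point (\cite{HNW}). The intermediate Ricci curvatures allow one to ask where the transition occurs.

\begin{defn}
Let $1\leq k\leq n-1$ and $\kappa\in\R$. A Riemannian $n$-manifold has $\ric_k\geq k\kappa$ if
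\[
\sum_{i=1}^k\sec(u,v_i)\geq k\kappa
\]
whenever $u,v_1,\dots,v_k$ are orthonormal.
\end{defn}

The cases $k=1$ and $k=n-1$ are $\sec\geq\kappa$ and $\ric\geq(n-1)\kappa$, and the condition weakens as $k$ grows. For submersions, the transition was located recently.

\begin{thmcite}[El-Hasan--Phelan--Wilhelm, \cite{EPW}]
Let $M^n\to B^b$ be a Riemannian submersion of compact manifolds, where $b\geq2$ and $M$ has $\ric_k>0$. If $k<b$, then $B$ has $\ric_k>0$. If $k\geq b$, then a $C^1$-small change of the submersion metric keeps $\ric_k>0$ on $M$ and creates arbitrarily negative Ricci curvature on $B$.
\end{thmcite}

The positive half of this result comes from the Gray--O'Neill Equation. In a general collapse there is no submersion, no upper curvature bound, and no smooth structure on the limit. We show that the threshold is nevertheless the same.

By the \emph{dimension} of a Ricci limit space $X$ we mean its rectifiable dimension. This is the integer $b$ such that almost every point has $\R^b$ as its only tangent cone (\cite{CN}). Equivalently, $b$ is the largest integer for which $\R^b$ occurs as a tangent cone (\cite{Ki}). We write $\cH^b$ for Hausdorff measure. The condition $\RCD(K,N)$ is the synthetic form of ``$\ric\geq K$ and dimension at most $N$,'' and an $\RCD(K,N)$ space is \emph{noncollapsed} if its measure is $\cH^N$ (\cite{DG}).

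\begin{thmalph}\label{main}
Let $(X,\dd)$ be a pointed Gromov--Hausdorff limit of complete Riemannian $n$-manifolds with $\ric_k\geq k\kappa$, and let $b$ be the dimension of $X$.
\begin{enumerate}
\item If $k<b$, then $(X,\dd,\cH^b)$ is a noncollapsed $\RCD((b-1)\kappa,b)$ space. Moreover, any open subset of $X$ that is a smooth Riemannian manifold has $\ric_k\geq k\kappa$.
\item Whenever $2\leq b\leq k<n$ and $\kappa<0$, there is such a limit for which $(X,\dd,\cH^b)$ is not a $\CD(K,\infty)$ space for any $K\in\R$.
\end{enumerate}
\end{thmalph}

The two extreme cases of the $\RCD$ conclusion were known. When $k=1$, the limit is an Alexandrov space, and the curvature-dimension condition is due to Petrunin \cite{Pet} and Zhang--Zhu \cite{ZZ}. When $k=n-1$, the hypothesis forces $b=n$, so there is no collapse, and the limit measure is a multiple of $\cH^n$ by Cheeger--Colding \cite{CC}. To our knowledge, Part 1 is new whenever $2\leq k<b<n$. Combined with \cite{DG} and \cite{KapM}, it rules out all three of the pathologies above.

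\begin{coralph}\label{structure}
Let $X$ be as in Theorem \ref{main}, with $k<b$.
\begin{enumerate}
\item The Hausdorff dimension of $X$ is $b$, and $\cH^b$ satisfies the Bishop and Bishop--Gromov inequalities for the $b$-dimensional space form of curvature $\kappa$.
\item Every tangent cone at every point of $X$ is a $b$-dimensional metric cone.
\item An open dense subset of $X$ of full measure is a topological $b$-manifold.
\end{enumerate}
\end{coralph}

Galaz-Garc\'ia, Kell, Mondino, and Sosa \cite{GKMS} proved that synthetic Ricci bounds descend to quotients. With this in mind, the authors of \cite{EPW} asked for a synthetic version of a lower bound on $\ric_k$. We obtain Part 1 of Theorem \ref{main} by supplying one. The condition, which we call $\Rk$, is a weak Hessian comparison for distance functions on an $\RCD$ space (Definition \ref{synthetic}).

\begin{thmalph}\label{synth thm}
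For $\RCD(K,N)$ spaces with $N<\infty$, the condition $\Rk$ has the following properties.
\begin{enumerate}
\item A complete Riemannian manifold of dimension greater than $k$ satisfies $\Rk$ if and only if $\ric_k\geq k\kappa$.
\item It is preserved by pointed measured Gromov--Hausdorff limits of $\RCD(K,N)$ spaces, whether or not they collapse.
\item It passes to the quotient by a compact Lie group of measure-preserving isometries.
\item If $(X,\dd,\m)$ satisfies $\Rk$ and has dimension $b>k$, then $(X,\dd,\cH^b)$ is an $\RCD((b-1)\kappa,b)$ space.
\end{enumerate}
\end{thmalph}

The conclusion of Part 4 does not involve $\m$, $K$, or $N$. Its proof occupies most of the paper. The condition $\Rk$ survives collapse because it is linear in the Hessian, but it only concerns geodesics that start at a single point. The curvature-dimension condition concerns every optimal transport. On a smooth manifold, Cordero-Erausquin, McCann, and Schmuckenschl\"ager \cite{CMS} pass from one to the other with Jacobi fields. These are not available on $X$, and we replace them by an averaging argument that uses the area formula in one endpoint of a geodesic and volume comparison in the other.

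\begin{remark}
Ketterer and Mondino \cite{KetM} characterized lower bounds on intermediate Ricci curvature of smooth manifolds by the transport of lower-dimensional measures. Reiser and Zarei \cite{RZ} study the local topology of manifolds with such bounds. The relation between $\cH^b$ and the trace of the Hessian, on which we rely throughout, is central to the work of Brena, Gigli, Honda, and Zhu \cite{BGHZ}. They prove an integration by parts formula for $\cH^b$ under a lower bound on the volume ratios of small balls. We have no such bound, and at the outset we do not know that $\cH^b$ is locally finite.
\end{remark}

Section \ref{prelim} fixes notation, proves Part 2 of Theorem \ref{main}, and lists the results on $\RCD$ spaces that we use. Section \ref{definition} defines $\Rk$ and proves Parts 1--3 of Theorem \ref{synth thm}. In Section \ref{charts} we construct bi-Lipschitz charts that contain whole arcs of almost every geodesic, and in Section \ref{hessians} we turn $\Rk$ into a pointwise inequality. Section \ref{geodesics} computes how Hausdorff measure is distorted along geodesics. Section \ref{verification} contains the averaging argument and finishes the proofs of Theorems \ref{main} and \ref{synth thm}.

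\section{Notation and Preliminary Results}\label{prelim}

Let $\sn$ be the solution of $\sn''+\kappa\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$. Set $\cs:=\sn'$ and $\md(r):=\int_0^r\sn$, so that $\cs=1-\kappa\md$. We fix $\ell_0>0$, with $\ell_0<\pi/\sqrt\kappa$ if $\kappa>0$, and put
\[
\alpha(\ell):=\Big(\frac{\sn\ell}{\ell}\Big)^{b-1},\qquad
\beta(\ell):=1+(b-1)\frac{\ell\cs\ell}{\sn\ell}\qquad\text{for }0\leq\ell\leq\ell_0.
\]
We write $\dd_p:=\dd(p,\cdot)$ and $\rho_p:=\frac12\dd_p^2$. Geodesics are minimizing and have constant speed, and $e_t(\gamma):=\gamma_t$. The Lebesgue measure of $S\subset\R^b$ is $|S|$.

\subsection{Limits of Dimension at Most $k$}
The examples for Part 2 of Theorem \ref{main} use the deformation of \cite{EPW}, in which a conformal change of the base is offset by warping the fibers.

Let $T^b$ and $T^{n-b}$ be flat tori. Let $w_\delta:T^b\to\R$ be the product of $(|x|^2+\delta)^{3/4}$ with a fixed cutoff function that equals $1$ near $0$. On $T^b\times T^{n-b}$ consider
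\[
g_\delta:=e^{2w_\delta}g_{T^b}+\delta^2e^{-8bw_\delta}g_{T^{n-b}},\qquad 0<\delta<1.
\]
The functions $w_\delta$ are uniformly bounded in $C^1$, and in $C^2$ away from $0$. At each point near $0$, the eigenvalues of $\hess w_\delta$ lie in an interval $[\lambda,2\lambda]$ with $\lambda>0$. By the formulas for conformal changes and warped products, the curvature operator there is at least $e^{-2w_\delta}\lambda\mathcal A-C$. Here $C$ is independent of $\delta$, and $\mathcal A$ has eigenvalues $-4$, $4b$, and $0$ on the horizontal, mixed, and vertical bivectors.

Suppose the unit vector $u$ makes angle $\vartheta$ with the horizontal space. The form $v\mapsto\inn{\mathcal A(u\wedge v),u\wedge v}$ on $u^\perp$ has $b-1$ eigenvalues that are at least $-4\cos^2\vartheta$, and its other eigenvalues are at least $4b\cos^2\vartheta$. Any $k\geq b$ of them therefore have a nonnegative sum. So after a fixed rescaling, all the $g_\delta$ have $\ric_k\geq k\kappa$.

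As $\delta\to0$ these manifolds converge to $(T^b,e^{2w_0}g_{T^b})$, up to the rescaling. Since $w_0=|x|^{3/2}$ near $0$, the Ricci curvature of the smooth part of the limit is not bounded below. This proves Part 2 of Theorem \ref{main}.

\subsection{Results on $\RCD$ Spaces}
From now on, $(X,\dd,\m)$ is an $\RCD(K,N)$ space with $N<\infty$ and $\operatorname{supp}\m=X$. It is proper, geodesic, and non-branching (\cite{Deng}). It is locally doubling and has a local Poincar\'e inequality (\cite{Raj}), so for Lipschitz $f$, $|\nabla f|$ is almost everywhere the pointwise Lipschitz constant (\cite{Che}).

Among the Lipschitz functions that are constant outside a compact set, let $\cT$ consist of those with $\Delta f\in L^\infty$, and let $\cS$ consist of those with $\Delta f\leq C$ weakly for some constant $C$. The Hopf--Lax semigroup is
\[
Q_tf(y):=\min_x\big(f(x)+\rho_y(x)/t\big).
\]
We use the following known results.

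\smallskip\noindent\textbf{(F1) Structure.} There is an integer $b$, the dimension of $X$, so that almost every point is \emph{regular}, meaning that its only tangent is $\R^b$ with a multiple of Lebesgue measure (\cite{MN,BS}). There is a Borel set $X^*$ of full measure such that
\[
\m=\theta\,\nu,\qquad\text{where }\nu:=\cH^b|_{X^*}\text{ and }0<\theta<\infty
\]
(\cite{KelM}). Thus $\m$ and $\nu$ have the same null sets. The dimension is lower semicontinuous under convergence of $\RCD(K,N)$ spaces (\cite{Ki}). Tangent cones vary continuously in the interior of a geodesic (\cite{CN,Deng}), so if the regular points of a geodesic are dense in it, then all of its interior points are regular.

\smallskip\noindent\textbf{(F2) Convergence} (\cite{AH1,AH2})\textbf{.} Let $X_i\to X$ be a convergent sequence of $\RCD(K,N)$ spaces. Functions that are bounded in $W^{1,2}$ on converging balls subconverge strongly in $L^2$ and weakly in $W^{1,2}$. If they are harmonic, then so is the limit, and on smaller balls the convergence is uniform and strong in $W^{1,2}$. Every harmonic function on an open subset of $X$ is locally such a limit, along a subsequence. If $f_i\to f$ strongly in $W^{1,2}$ with bounded Lipschitz constants, and $g_i\to g$ weakly in $W^{1,2}$, then $\inn{\nabla f_i,\nabla g_i}\to\inn{\nabla f,\nabla g}$ weakly in $L^2$.

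\smallskip\noindent\textbf{(F3) Hessians} (\cite{G2})\textbf{.} Each $\psi\in\cT$ has a symmetric Hessian, which obeys the chain rule and satisfies $\int|\hess\psi|^2\leq\int((\Delta\psi)^2-K|\nabla\psi|^2)$. For $\psi,u\in\cT$, the function $\inn{\nabla\psi,\nabla u}$ is in $W^{1,2}$, and
\begin{equation}\label{leibniz}
\nabla\inn{\nabla\psi,\nabla u}=\hess\psi(\nabla u)+\hess u(\nabla\psi).
\end{equation}
The gradients and Hessians of $\psi$ and $u$ agree almost everywhere on $\{\psi=u\}$. Functions with bounded Laplacian satisfy interior gradient estimates (\cite{Jiang}). Using the cutoff functions of \cite{MN}, a harmonic function therefore agrees on each compact subset of its domain with an element of $\cT$, with uniform estimates.

\smallskip\noindent\textbf{(F4) Laplacian comparison} (\cite{G1})\textbf{.} The functions $\min\{\rho_p,R\}$ lie in $\cS$. If $\phi$ is Lipschitz and constant outside a compact set, then $Q_t\phi\in\cS$, with a Laplacian bound that is locally uniform in $t>0$.

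\smallskip\noindent\textbf{(F5) The obstacle problem} (\cite{GM})\textbf{.} Suppose $f^+,-f^-\in\cS$ have Laplacian at most $C\geq0$, and $f^-\leq f^+$ with equality outside a compact set. Then the function $\psi$ of least Dirichlet energy with $f^-\leq\psi\leq f^+$ lies in $\cT$, and $|\Delta\psi|\leq C$.

\smallskip\noindent\textbf{(F6) Minimizers} (\cite{G3}, see also \cite{MS})\textbf{.} Let $f\in\cS$ and $h>0$. For almost every $y$, the function $f+\rho_y/h$ has a unique minimum point $F_h(y)$, and $(F_h)_*\m\leq c(h)\m$. The function $c$ depends only on $X$ and on upper bounds for $\Delta f$, $\Lip f$, and the oscillation of $f$. It satisfies $c(h)\to1$ as $h\to0$.

\smallskip\noindent\textbf{(F7) Optimal transport} (\cite{GRS,GH})\textbf{.} Let $\mu_0,\mu_1$ be probability measures with bounded support and $\mu_1\leq C\m$. They are joined by a unique optimal plan $\Pi$ of geodesics $[0,1]\to X$. It is concentrated on a set on which $e_t$ is injective for every $t\in(0,1]$. For these $t$, the measure $\mu_t:=(e_t)_*\Pi$ has an $\m$-density $\sigma_t$, and
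\begin{equation}\label{compress}
\sigma_t(\gamma_t)\leq c_t\,\sigma_1(\gamma_1)\quad\text{for $\Pi$-almost every }\gamma,
\end{equation}
where $c_t$ is continuous on $(0,1]$ and $c_1=1$. There is a Lipschitz function $\phi$, constant outside a compact set, with $Q_1\phi(\gamma_1)=\phi(\gamma_0)+\frac12\dd(\gamma_0,\gamma_1)^2$ almost surely. We call any such $\phi$ a \emph{potential} and set $\phi_t:=Q_t\phi$. For $u\in W^{1,2}$ and $0<s<t<1$,
\begin{equation}\label{first var}
u(\gamma_t)-u(\gamma_s)=\int_s^t\inn{\nabla u,\nabla\phi_\tau}(\gamma_\tau)\,d\tau\quad\text{for $\Pi$-almost every }\gamma.
\end{equation}

\smallskip
We also need the following immediate consequence of Lusin's theorem.

\begin{lemma}\label{lusin}
Let $F_i$ be maps from a finite measure space $(Y,\mu)$ to a bounded subset of $X$. Suppose that $F_i\to F$ almost everywhere and $(F_i)_*\mu\leq C\m$. Then $g\circ F_i\to g\circ F$ in measure for every Borel function $g:X\to\R$.
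\end{lemma}

\section{Definition of the Synthetic Bound}\label{definition}

We want to take the trace of a Hessian over a field of planes. The planes we use are spanned by gradients of harmonic functions, because these can be lifted along a collapsing sequence.

Let $U=(u_1,\dots,u_m)$ be harmonic on an open set $\Omega\subset X$. Let $G=(\inn{\nabla u_a,\nabla u_c})$ be its Gram matrix and $\hat G$ the adjugate of $G$. By (F3), both are locally bounded and locally in $W^{1,2}$. Set
\[
A:=\sum_{a,c}\hat G_{ac}\,du_a\otimes du_c,\qquad
W:=\sum_{a,c}\Big(\inn{\nabla u_a,\nabla\hat G_{ac}}\nabla u_c+\tfrac12\hat G_{ac}\nabla G_{ac}\Big).
\]
Then $A$ is nonnegative and locally bounded, and $W\in L^2_{\mathrm{loc}}$. For $f$ locally Lipschitz, and $\eta$ Lipschitz with compact support in $\Omega$, define
\begin{equation}\label{LU}
\inn{L_Uf,\eta}:=-\int\Big(A(\nabla f,\nabla\eta)+\eta\inn{W,\nabla f}\Big)\,d\m.
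\end{equation}
If $f\in\cT$, we can test $\Delta u_a=0$ against $\eta\hat G_{ac}\inn{\nabla f,\nabla u_c}$, sum, and use \eqref{leibniz}. This gives
\begin{equation}\label{LU smooth}
L_Uf=\sum_{a,c}\hat G_{ac}\hess f(\nabla u_a,\nabla u_c).
\end{equation}
The right side is $\det G$ times the trace of $\hess f$ over the span of the $\nabla u_a$.

\begin{defn}\label{synthetic}
The space $X$ satisfies $\Rk$ if
\begin{equation}\label{Rk}
L_U(\md\circ\dd_p)\leq m\,\cs(\dd_p)\det G
\end{equation}
in the sense of distributions, for every $p\in X$, every $m>k$, and every harmonic map $U$ from an open subset of $X$ to $\R^m$. If $\kappa>0$, we also require $\operatorname{diam}X\leq\pi/\sqrt\kappa$.
\end{defn}

\begin{proof}[Proof of Parts 1--3 of Theorem \ref{synth thm}]
Throughout, $f_p:=\md\circ\dd_p$.

(1) Suppose $\ric_k\geq k\kappa$. The diameter bound is Myers' theorem. Off the cut locus, $\nabla\dd_p$ is an eigenvector of $\hess f_p$ with eigenvalue $\cs(\dd_p)$. By the second variation formula, any $k$ of the other eigenvalues have sum at most $k\cs(\dd_p)$ (cf.\ \cite{Shen}). Hence the trace of $\hess f_p$ on any $m$-plane with $m>k$ is at most $m\cs(\dd_p)$. As $f_p$ is locally semiconcave, the singular part of its distributional Hessian is nonpositive, and \eqref{Rk} follows.

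Conversely, by using harmonic coordinates, any $(k+1)$-plane at any point can be realized as the span of the $\nabla u_a$. Apply \eqref{Rk} near $p$ to planes that contain $\nabla\dd_p$. On $\nabla\dd_p^\perp$ we have
\[
\hess\dd_p=\tfrac1{\dd_p}\,g-\tfrac{\dd_p}3R(\cdot,\nabla\dd_p,\nabla\dd_p,\cdot)+O(\dd_p^2),
\]
and letting $\dd_p\to0$ gives $\ric_k\geq k\kappa$ at $p$.

(2) Let $X_i\to X$, where each $X_i$ satisfies $\Rk$. By a partition of unity, it is enough to test \eqref{Rk} against $\eta\geq0$ supported in a small ball. Choose $p_i\to p$, harmonic maps $U_i\to U$ as in (F2), and uniformly Lipschitz $\eta_i\geq0$ that converge to $\eta$ and are supported in the domain of $U_i$.

Since $|\nabla f_{p_i}|=\sn(\dd_{p_i})$, the functions $f_{p_i}$ converge strongly in $W^{1,2}_{\mathrm{loc}}$. The matrices $G_i$ and $\hat G_i$ are uniformly bounded and converge strongly in $L^2$. By (F3) they are bounded in $W^{1,2}$, so they also converge weakly in $W^{1,2}$. Each term of \eqref{LU} contains exactly one of the weakly convergent gradients $\nabla\eta_i$, $\nabla G_i$, $\nabla\hat G_i$, and its other factors are bounded and converge strongly. So both sides of \eqref{Rk} pass to the limit.

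(3) Let $\pi:X\to X/\mathsf G$ be the quotient map. By \cite{GKMS}, the quotient with the measure $\pi_*\m$ is an $\RCD(K,N)$ space. Pulling back by $\pi$ preserves pointwise Lipschitz constants, and hence inner products of gradients. By averaging test functions, it also preserves harmonicity. So it suffices to show that $f_{\pi(p)}\circ\pi=\inf_{g\in\mathsf G}f_{gp}$ satisfies
\begin{equation}\label{super}
L_Uf\leq m(1-\kappa f)\det G.
\end{equation}

Suppose $f_1$ and $f_2$ satisfy \eqref{super}. Let $\chi:\R\to[0,1]$ be smooth and nondecreasing. Test the two inequalities against $\eta\chi(f_2-f_1)$ and $\eta(1-\chi(f_2-f_1))$, respectively, and add. The terms involving $\chi'$ contribute
\[
\int\eta\,\chi'\,A\big(\nabla(f_2-f_1),\nabla(f_2-f_1)\big)\,d\m\geq0
\]
to the left side, so we can discard them. Letting $\chi$ tend to the indicator function of $(0,\infty)$ shows that $\min\{f_1,f_2\}$ satisfies \eqref{super}. Finally, \eqref{super} is preserved by locally uniform limits with locally bounded Lipschitz constants. Taking minima over finer and finer finite subsets of the orbit of $p$ completes the proof.
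\end{proof}

\section{Construction of Charts}\label{charts}

Rectifiability provides charts that cover almost every point. To follow a density along a geodesic, we need charts that cover \emph{every} interior point of almost every geodesic. This section does not use $\Rk$.

\begin{defn}
A \emph{chart} is a pair $(E,U)$, where $E\subset X$ is compact and $U\in\cT^b$ is harmonic near $E$, with the following properties. The Gram matrix $G$ has a continuous, positive definite representative on $E$, and
\begin{equation}\label{isometry}
\frac{|G(x)^{-1/2}(U(y)-U(x))|}{\dd(x,y)}\longrightarrow1\quad\text{as }\dd(x,y)\to0,
\end{equation}
uniformly for $x\in E$ and $y\in X$. The chart is \emph{small} if $U|_E$ is bi-Lipschitz.
\end{defn}

Compact subsets of $E$ of small enough diameter give small charts. In a small chart, \eqref{isometry} implies that
\begin{equation}\label{nu}
d\nu=(\det G)^{-1/2}\,du_1\cdots du_b\quad\text{on }E\cap X^*.
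\end{equation}
We write $\partial f\in\R^b$ for the approximate differential of $f\circ U^{-1}$ on $U(E\cap X^*)$. If $f$ is Lipschitz or in $W^{1,2}$, then off a set of arbitrarily small measure it agrees on $E$ with a $C^1$ function of $U$. Hence
\begin{equation}\label{gradient}
\nabla f=\sum_a\partial_af\,\nabla u_a\quad\text{almost everywhere on }E.
\end{equation}

A \emph{test plan} is a probability measure $\Pi$ on geodesics, all defined on one compact interval and contained in one bounded set, such that $(e_t)_*\Pi\leq C\m$ for all $t$.

\begin{lemma}\label{chart lemma}
There are countably many maps $U\in\cT^b$, each with an increasing sequence of sets $E_L(U)$, $L\in\mathbb N$, so that every $(E_L(U),U)$ is a chart and the following hold for every test plan $\Pi$ and $\Pi$-almost every $\gamma$.
\begin{enumerate}
\item Every regular point of $\gamma$ lies in some $E_L(U)$.
\item If $\gamma_t\in E_L(U)$, then some $E_{L'}(U)$ contains $\gamma_\tau$ for all $\tau$ near $t$.
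\end{enumerate}
In particular, these charts cover almost all of $X$.
\end{lemma}

We first prove a three circles inequality. It plays the role of the transformation theorem of \cite{CJN}. Call $(x,r)$ \emph{$\delta$-Euclidean} if $r\leq1$ and $(X,\dd/r,\m/\m(B_r(x)),x)$ is $\delta$-close to normalized $\R^b$ in the pointed measured Gromov--Hausdorff sense.

\begin{lemma}\label{three circles}
There is a $\delta>0$ with the following property. Let $(x,r)$ be $\delta$-Euclidean, let $u$ be harmonic on $B_r(x)$, and set $D(s):=\fint_{B_s(x)}|\nabla u|^2$. If $D(r/2)\geq2^{-1/4}D(r)>0$, then $D(r/4)\geq2^{-1/4}D(r/2)$.
\end{lemma}

\begin{proof}
Otherwise, rescaling and (F2) give a nonconstant harmonic function on the unit ball of $\R^b$ with
\[
D(1)\leq2^{1/4}D(1/2)\quad\text{and}\quad D(1/4)\leq2^{-1/4}D(1/2).
\]
Here $D(s)=\sum_{j\geq0}c_js^{2j}$ with $c_j\geq0$. So $D(1/2)^2\leq D(1)D(1/4)$, with equality only if the sum has a single term. Equality must then hold in all three inequalities, which gives $4^j=2^{1/4}$ for an integer $j$. This is impossible.
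\end{proof}

\begin{proof}[Proof of Lemma \ref{chart lemma}]
Let $x$ be regular. For every small enough rational $r$, all $(x,s)$ with $s\leq r$ are $\delta$-Euclidean, and by (F2) there is a harmonic map $U:B_{4r}(x)\to\R^b$ for which $\fint_{B_{2r}(x)}|G-I|$ is as small as we like. We make it so small that every nonzero linear combination of the $u_a$ satisfies $D(r/2)\geq2^{-1/4}D(r)>0$ about every center in $B_r(x)$.

For each $r$, the set of regular points for which $r$ is small enough in this sense is covered by countably many of the balls $B=B_r(x)$. We obtain countably many pairs $(B,U)$. By iterating Lemma \ref{three circles}, each regular point $x'$ lies in the ball $B$ of a pair for which
\begin{equation}\label{slow decay}
\liminf_{s\to0}\ s^{-1/4}\fint_{B_s(x')}|\nabla(\omega\cdot U)|^2>0\quad\text{for all }\omega\in\R^b\setminus\{0\}.
\end{equation}
After changing $U$ outside $3B$, we may assume that $U\in\cT^b$.

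Fix a pair $(B,U)$, and let $A_L$ be the relatively closed set of $x\in B$ such that
\[
\fint_{B_s(x)}|\nabla G|^2\leq\frac Ls\quad\text{for all }s\leq r.
\]
By the Vitali covering lemma, $B\setminus A_L$ is covered by balls $B_{5s_j}(x_j)$ with $\sum_j\m(B_{s_j}(x_j))/s_j\leq C/L$. A geodesic of a test plan that meets $B_{5s_j}(x_j)$ spends time at least $cs_j$ in $B_{6s_j}(x_j)$. Thus the probability that it meets $B\setminus A_L$ is at most $C/L$. It follows that for almost every $\gamma$ and every pair $(B,U)$,
\begin{equation}\label{avoid}
\gamma\cap B\subset A_L\quad\text{for some }L.
\end{equation}

By the Poincar\'e inequality and a telescoping sum, $G$ has a Lebesgue value at every $x\in A_L$, and
\begin{equation}\label{holder}
\fint_{B_s(x)}|G-G(x)|\leq C\sqrt{Ls}
\end{equation}
for small $s$. In particular, $G$ is continuous on $A_L$. If $x'\in A_L$ satisfies \eqref{slow decay}, then $G(x')$ is positive definite, since for $\omega$ in its kernel the averages in \eqref{slow decay} would be $O(s^{1/2})$. Set
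\[
E_L(U):=\big\{x\in A_L\cap(1-\tfrac1L)\overline B:\ G(x)\geq\tfrac1LI\big\}.
\]
Parts 1 and 2 now follow from \eqref{avoid} and the continuity of $G$. The last assertion of the lemma is Part 1 for constant curves.

It remains to check \eqref{isometry}. Let $x_i\in E_L(U)$ and $s_i:=\dd(x_i,y_i)\to0$, and rescale $X$ about $x_i$ by $1/s_i$. By \eqref{holder} and (F2), the maps $G(x_i)^{-1/2}(U-U(x_i))/s_i$ subconverge to $b$ harmonic functions with orthonormal gradients on an $\RCD(0,N)$ space. By the splitting theorem (see \cite{ABS}), this space is $\R^b\times Y$, and the limit map is the projection to $\R^b$. Its dimension is at most $b$ by (F1), so $Y$ is a point. The limit map is therefore an isometry, which proves \eqref{isometry}.
\end{proof}

\section{Pointwise Hessian Comparison}\label{hessians}

We say that a locally Lipschitz function $f$ \emph{has a Hessian almost everywhere} if almost all of $X$ is covered by countably many sets $\{f=\psi\}$ with $\psi\in\cT$. On such a set we put $\hess f:=\hess\psi$. By (F3) this is well defined, linear in $f$, and obeys the chain rule.

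\begin{lemma}\label{ae hessian}
Let $f\in\cS$. Then almost all of $X$ is covered by countably many sets $\{f=\psi\}$, where $\psi\in\cT$ and $\min f\leq\psi\leq f$. In particular, $f$ and the functions $\rho_p$ have Hessians almost everywhere.
\end{lemma}

\begin{proof}
The function $f^-:=-Q_h(-Q_hf)$ lies between $\min f$ and $f$. It equals $f$ outside a compact set and on the image of the map $F_h$ from (F6). By (F4) and (F5), there is a $\psi_h\in\cT$ with $f^-\leq\psi_h\leq f$. The map $F_h$ moves points by at most $2h\Lip f$, so for concentric balls,
\[
\m(B_{R-2h\Lip f})\leq c(h)\,\m\big(B_R\cap\{f=\psi_h\}\big).
\]
Now let $h\to0$ along a sequence.
\end{proof}

\begin{lemma}\label{coordinates}
Suppose $f$ has a Hessian almost everywhere, and let $(E,U)$ be a small chart. At almost every point of $E$, the map $\partial f$ has a symmetric approximate differential $\partial^2f$, and
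\begin{equation}\label{trace formula}
\tr\hess f=\tr(G\,\partial^2f)+\sum_a\partial_af\,\tr\hess u_a.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $f\in\cT$. By \eqref{gradient}, $\inn{\nabla f,\nabla u_c}=\sum_aG_{ac}\partial_af$ on $E$. The left side and $G$ are Sobolev functions, so $\partial f$ is approximately differentiable almost everywhere. Differentiating this identity and using \eqref{leibniz} gives
\[
\hess f=\sum_{a,c}\partial_c\partial_af\,du_c\otimes du_a+\sum_a\partial_af\,\hess u_a,
\]
and both assertions follow.
\end{proof}

For the rest of the paper, we assume that $X$ satisfies $\Rk$ and that $b>k$.

\begin{prop}\label{pointwise}
Let $p\in X$. At almost every point, the trace of $\hess(\md\circ\dd_p)$ on every $m$-plane with $k<m\leq b$ is at most $m\cs(\dd_p)$. In particular,
\begin{equation}\label{trace comparison}
\tr\hess\rho_p\leq\beta(\dd_p)\quad\text{almost everywhere on }B_{\ell_0}(p).
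\end{equation}
\end{prop}

\begin{proof}
The function $f:=\md\circ\dd_p$ is a smooth nondecreasing function of $\rho_p$. So by Lemma \ref{ae hessian}, it suffices to work on a set $\{f=\psi\}$ with $\psi\in\cT$ and $v:=f-\psi\geq0$.

Let $U$ be a harmonic map to $\R^m$. Then $L_Uv\leq g$, where $g:=m\cs(\dd_p)\det G-L_U\psi$ is in $L^2_{\mathrm{loc}}$. Test this against $\eta\chi_\delta$, where $\eta\geq0$ and $\chi_\delta:=(1-v/\delta)_+$. Since $A\geq0$, we get
\[
\int g\,\eta\chi_\delta\,d\m\geq-\int\chi_\delta\big(A(\nabla v,\nabla\eta)+\eta\inn{W,\nabla v}\big)\,d\m.
\]
As $\nabla v=0$ almost everywhere on $\{v=0\}$, the right side tends to $0$ with $\delta$. Thus $g\geq0$ almost everywhere on $\{v=0\}$. By \eqref{LU smooth}, this is the desired bound on the span of the $\nabla u_a$, wherever $\det G>0$.

Let the components of $U$ run through the rational linear combinations of the components of the charts of Lemma \ref{chart lemma}. At almost every point this gives a dense set of $m$-planes, which proves the first assertion. The case $m=b$ and the chain rule give \eqref{trace comparison}.
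\end{proof}

\section{Analysis Along Geodesics}\label{geodesics}

The distortion of $\m$ along a transport is governed by the Laplacian of the potential. The next result says that the distortion of $\nu$ is governed by the trace of its Hessian. The proof adapts the method of Crippa and De Lellis \cite{CDL} to the charts of Section \ref{charts}. For related results on flows in $\RCD$ spaces, see \cite{BS,CGP}.

\begin{prop}\label{jacobian}
Let $\Pi$ and $\phi$ be as in {\rm(F7)}. For $0<t\leq1$ write $\mu_t=\varrho_t\nu$, and set $H_t(\gamma):=\tr\hess\phi_t(\gamma_t)$.
\begin{enumerate}
\item If $0<s<t<1$, then for $\Pi$-almost every $\gamma$, the function $\tau\mapsto H_\tau(\gamma)$ is integrable on $[s,t]$, and
\begin{equation}\label{jacobian formula}
\varrho_s(\gamma_s)=\varrho_t(\gamma_t)\exp\int_s^tH_\tau(\gamma)\,d\tau.
\end{equation}
\item There is a sequence $t_i\uparrow1$ with $\limsup_i\varrho_{t_i}(\gamma_{t_i})\leq\varrho_1(\gamma_1)$ for $\Pi$-almost every $\gamma$.
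\end{enumerate}
\end{prop}

\begin{proof}
Since $\varrho_t=\theta\sigma_t$, Part 2 follows from \eqref{compress} and Lemma \ref{lusin} with $g=\theta$.

For Part 1, note that $-Q_{1-\tau}(-\phi_1)\leq\phi_\tau$, with equality at $\gamma_\tau$. Let $\psi_\tau\in\cT$ be the function between these two given by (F5). It depends continuously on $\tau$ in the uniform norm, because the obstacles do. Its Laplacian is uniformly bounded for $\tau\in[s,t]$, so we can choose its derivatives to be jointly measurable. At $\gamma_\tau$, the first and second derivatives of $\psi_\tau$ and $\phi_\tau$ agree almost surely. In particular, $H_\tau(\gamma)$ is square integrable in $(\tau,\gamma)$ by (F3) and \eqref{compress}.

The restriction of $\Pi$ to $[s,t]$ is a test plan, and by (F1) almost every $\gamma$ is regular on all of $[s,t]$. By Lemma \ref{chart lemma}, almost every $\gamma|_{[s,t]}$ can be cut at finitely many rational times into arcs that lie in small charts from a fixed countable family. Since \eqref{jacobian formula} is multiplicative, it suffices to prove it on the set $\Gamma$ of geodesics that map $[s,t]$ into one small chart $(E,U)$.

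Set $v_\tau:=(\inn{\nabla\psi_\tau,\nabla u_a})_{a=1}^b$. By \eqref{first var},
\begin{equation}\label{ode}
\frac{d}{d\tau}U(\gamma_\tau)=v_\tau(\gamma_\tau).
\end{equation}
The maps $v_\tau$ are uniformly bounded in $W^{1,2}$. The Poincar\'e inequality and the maximal theorem give functions $g_\tau:E\to[0,\infty]$, uniformly bounded in $L^2(\m)$, such that
\begin{equation}\label{hajlasz}
|v_\tau(x)-v_\tau(x')|\leq\big(g_\tau(x)+g_\tau(x')\big)|U(x)-U(x')|\quad\text{for }x,x'\in E.
\end{equation}
The integral $\int_s^tg_\tau(\gamma_\tau)\,d\tau$ is finite almost surely. After splitting $\Gamma$ into countably many sets, we may assume that it is bounded on $\Gamma$. We also discard a null set so that every $\gamma\in\Gamma$ satisfies \eqref{ode}, $\gamma_s\in X^*$, and $\varrho_s(\gamma_s)>0$.

Let $S:=\{U(\gamma_s):\gamma\in\Gamma\}$. By \eqref{ode}, \eqref{hajlasz}, and Gr\"onwall's inequality, the maps
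\[
\Phi_\tau:S\to\R^b,\qquad U(\gamma_s)\mapsto U(\gamma_\tau),
\]
are well defined and uniformly bi-Lipschitz. They satisfy $\Phi_r(z)=z+\int_s^rV_\tau(z)\,d\tau$, where $V_\tau:=v_\tau\circ U^{-1}\circ\Phi_\tau$.

We may take approximate differentials under this integral. Indeed, fix $\omega\in\R^b$, and consider the difference quotients of $V_\tau$ between points $z$ and $z+h\omega$ of $S$. As $h\to0$ they converge in measure to $DV_\tau(z)\omega$. By \eqref{hajlasz} they are dominated by $\tilde g(\tau,z)+\tilde g(\tau,z+h\omega)$ for some $\tilde g\in L^1([s,t]\times S)$. So they are uniformly integrable, and they converge in $L^1$. The chain rule now gives
\[
D\Phi_r=I+\int_s^r\partial v_\tau(\gamma_\tau)\,D\Phi_\tau\,d\tau,
\]
and by Liouville's formula,
\begin{equation}\label{liouville}
\det D\Phi_t=\exp\int_s^t\tr\partial v_\tau(\gamma_\tau)\,d\tau\quad\text{almost everywhere on }S.
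\end{equation}
By \eqref{gradient} and \eqref{leibniz},
\begin{align*}
\tr\partial v_\tau&=\sum_{a,c}(G^{-1})_{ac}\big\langle\nabla\inn{\nabla\psi_\tau,\nabla u_a},\nabla u_c\big\rangle\\
&=\tr\hess\psi_\tau+\tfrac12\inn{\nabla\psi_\tau,\nabla\log\det G}.
\end{align*}
By \eqref{first var}, the last term integrates to $\frac12\log(\det G(\gamma_t)/\det G(\gamma_s))$. In view of \eqref{nu} and \eqref{liouville}, the Jacobian of $\gamma_s\mapsto\gamma_t$ with respect to $\nu$ is $\exp\int_s^tH_\tau\,d\tau$. Since $e_s$ and $e_t$ are injective, this is \eqref{jacobian formula}.
\end{proof}

For each $p$, almost every $y$ is joined to $p$ by a unique geodesic $\gamma^{p,y}:[0,1]\to X$, which we orient from $p$ to $y$.

\begin{cor}\label{contraction}
Let $0<t<1$, and let $Y\subset B_{\ell_0}(p)$ and $Y'\subset X$ be Borel sets with $\gamma^{p,y}_t\in Y'$ for all $y\in Y$. Then
\[
\int_Yt^b\,\frac{\alpha(t\dd_p)}{\alpha(\dd_p)}\,d\nu\leq\nu(Y').
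\]
\end{cor}

\begin{proof}
We may assume $\m(Y)>0$. Take $\mu_0=\delta_p$ and $\mu_1=\m|_Y/\m(Y)$. For large $R$, the function $\phi=\min\{\ell_0\dd_p,R\}$ is a potential, and $\phi_\tau=\rho_p/\tau$ on $B_{\tau\ell_0}(p)$. If $\gamma$ has length $\ell$, then \eqref{trace comparison} gives
\[
H_\tau(\gamma)\leq\frac{\beta(\tau\ell)}\tau=\frac d{d\tau}\log\big(\tau^b\alpha(\tau\ell)\big).
\]
By both parts of Proposition \ref{jacobian}, $\varrho_t(\gamma_t)^{-1}\geq t^b\alpha(t\ell)\alpha(\ell)^{-1}\varrho_1(\gamma_1)^{-1}$. Integrate this with respect to $\Pi$.
\end{proof}

Letting $t\to0$ gives a substitute for the usual bound on the Jacobian of the exponential map.

\begin{prop}\label{log map}
Let $(E_L(U),U)$ be one of the charts of Lemma \ref{chart lemma}. For almost every $x\in E_L(U)$ and every closed ball $S\subset\R^b$,
\begin{equation}\label{log inequality}
\int_{\{y\in B_{\ell_0}(x)\,:\ \partial\rho_y(x)\in S\}}\frac{d\nu(y)}{\alpha(\dd(x,y))}\leq\sqrt{\det G(x)}\;|S|.
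\end{equation}
In particular, $\nu$ is locally finite.
\end{prop}

\begin{proof}
Choose $x$ and $y$ independently, with the law of the normalized restriction of $\m$ to a large ball. Applying \eqref{compress} from either endpoint shows that the law of $\gamma=\gamma^{x,y}$ is a test plan. By Lemma \ref{chart lemma} and Fubini's theorem, the following then hold for almost every $x\in E_L(U)$ and almost every $y$.
\begin{enumerate}
\item[(a)] An initial arc of $\gamma$ lies in some $E_{L'}(U)$.
\item[(b)] With $\xi:=\partial\rho_y(x)$ and $\ell:=\dd(x,y)$, we have $|G(x)^{1/2}\xi|=\ell$ and
\[
\rho_y(x')=\rho_y(x)+\xi\cdot(U(x')-U(x))+o(\dd(x,x')).
\]
\end{enumerate}
The expansion in (b) holds for $x'$ in the chart by Rademacher's theorem. It extends to all $x'$ when $x$ is a density point of the chart, because $\m$ is doubling and both $\rho_y$ and $U$ are locally Lipschitz.

Let $w_t:=G(x)^{-1/2}(U(\gamma_t)-U(x))/t$. By \eqref{isometry}, $|w_t|\to\ell$ as $t\to0$. Since $\rho_y(\gamma_t)=\frac12(1-t)^2\ell^2$, (b) gives $G(x)^{1/2}\xi\cdot w_t\to-\ell^2$. Hence $w_t\to-G(x)^{1/2}\xi$, that is,
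\begin{equation}\label{velocity}
U(\gamma_t)=U(x)-tG(x)\xi+o(t).
\end{equation}

Fix $L'$ and an open ball $S'\supset S$, and set
\[
Y_t':=E_{L'}(U)\cap B_{t\ell_0}(x)\cap U^{-1}\big(U(x)-tG(x)S'\big).
\]
By \eqref{nu} and the continuity of $G$, $\nu(Y_t')\leq(1+o(1))\,t^b\sqrt{\det G(x)}\,|S'|$. If $y$ is in the domain of integration of \eqref{log inequality} and satisfies (a) for this $L'$, then \eqref{velocity} shows that $\gamma_t\in Y_t'$ for all small $t$. Apply Corollary \ref{contraction}, divide by $t^b$, and use Fatou's lemma. Letting $L'\to\infty$ and shrinking $S'$ to $S$ gives \eqref{log inequality}.

Taking $S$ large shows that $\nu(B_{\ell_0}(x))<\infty$ for a dense set of points $x$.
\end{proof}

\section{Verification of the Curvature-Dimension Condition}\label{verification}

The main step is a sharp Alexandrov--Bakelman--Pucci estimate for $\nu$. On smooth manifolds, estimates of this type are due to Cabr\'e \cite{Cab}. The difficulty on $X$ is that our information holds only for almost every pair $(x,y)$, while the pairs that occur in a transport form a null set. We therefore average over perturbations of the potential, in the manner of Jensen's lemma. The use of (F6) to obtain generic contact points follows \cite{G3,MS}.

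\begin{prop}\label{abp}
Let $f\in\cS$ with $\Lip f<\ell_0/2$, and let $F(y)$ be the minimum point of $f+\rho_y$. Writing $\ell=\dd(x,y)$, set
\[
\Lambda(x,y):=\alpha(\ell)\left(\frac{\beta(\ell)+\tr\hess f(x)}b\right)_+^b.
\]
Then for every Borel function $\zeta:X\to[0,\infty)$,
\begin{equation}\label{abp inequality}
\int\frac{\zeta(F(y))}{\Lambda(F(y),y)}\,d\nu(y)\leq\int\zeta\,d\nu,
\end{equation}
with the convention $0/0=0$.
\end{prop}

\begin{proof}
Both sides are countably additive in $\zeta$, and by (F6) neither sees a change of $\zeta$ on a null set. So we may assume that $\zeta$ vanishes outside $E\cap X^*$, where $(E,U)$ is a small chart contained in one of those of Lemma \ref{chart lemma}. We may also assume that $E$ lies in a ball $B$ of radius $\ell_0/2$, and that the functions $\tr\hess u_a$ are bounded on $E$.

Fix $\epsilon>0$, and define $\Lambda_\epsilon$ by replacing $(\,\cdot\,)_+^b$ with $((\,\cdot\,)_++\epsilon)^b$ in the formula for $\Lambda$. By monotone convergence, it is enough to prove \eqref{abp inequality} for $\Lambda_\epsilon$.

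\smallskip\noindent\emph{Step 1: Generic contact points.} For small $\delta>0$, $z\in B$, and $\omega\in\R^b$ with $|\omega|\leq\delta$, we minimize
\begin{equation}\label{perturbed}
f+\delta\rho_z+\omega\cdot U+\rho_y.
\end{equation}
We only consider $y$ within distance $\ell_0$ of $B$. If $\delta$ is small, then all minimum points are at distance less than $\ell_0$ from $y$. They do not change if one of $\rho_z$, $\rho_y$ is truncated at a large fixed height, which we do tacitly whenever we apply (F6).

For a function $g$, let $N(g)$ be the set of points of $E$ that are not in $X^*$, or at which $\partial g$ or $\partial^2g$ fails to exist. By Lemmas \ref{ae hessian} and \ref{coordinates}, the sets $N(f)$, $N(\rho_y)$, and $N(\rho_z)$ are null. The condition $x\in N(\rho_y)$ is jointly measurable in $(x,y)$.

For fixed $(y,\omega)$, apply (F6) in the variable $z$, with $h=1/\delta$. For almost every $z$, the minimum point of \eqref{perturbed} is unique and lies outside $N(f)\cup N(\rho_y)$. For fixed $(z,\omega)$, apply (F6) in the variable $y$. For almost every $y$, the minimum point lies outside $N(\rho_z)$. By Fubini's theorem we can therefore fix $z\in B$ so that for almost every $(y,\omega)$, the function \eqref{perturbed} has a unique minimum point $F_\omega(y)$, and
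\begin{equation}\label{generic}
F_\omega(y)\notin N_y:=N(f)\cup N(\rho_z)\cup N(\rho_y).
\end{equation}

\smallskip\noindent\emph{Step 2: The area formula in $x$.} Put $g_y:=f+\delta\rho_z+\rho_y$. Let $\Gamma_y$ be the set of points of $E\setminus N_y$ that minimize $g_y+\omega\cdot U$ for some $|\omega|\leq\delta$. At such a point $x$ we must have $\omega=-\partial g_y(x)$.

For $x,x'\in\Gamma_y$, adding the two inequalities that express minimality gives
\[
\big(\partial g_y(x)-\partial g_y(x')\big)\cdot\big(U(x)-U(x')\big)\geq0.
\]
So the symmetric matrix $\partial^2g_y$ is nonnegative at almost every point of $\Gamma_y$. Since $|\partial g_y|\leq\delta$ on $\Gamma_y$, \eqref{trace formula} and \eqref{trace comparison} give
\[
\tr(G\,\partial^2g_y)\leq\tr\hess f+\beta(\ell)+C\delta
\]
almost everywhere on $\Gamma_y$, with $C$ independent of $y$, $z$, and $\delta$. If $C\delta\leq b\epsilon$, the arithmetic--geometric mean inequality yields
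\begin{equation}\label{amgm}
\det(G\,\partial^2g_y)(x)\leq\frac{\Lambda_\epsilon(x,y)}{\alpha(\ell)}.
\end{equation}

The map $\partial g_y$ is approximately differentiable at \emph{every} point of $\Gamma_y$. Hence $\Gamma_y$ is a countable union of sets on which it is Lipschitz (\cite[3.1.8]{Fed}), and the area formula applies. By \eqref{generic}, \eqref{nu}, and \eqref{amgm}, for almost every $y$,
\begin{align}
\int_{|\omega|\leq\delta}\frac{\zeta(F_\omega(y))}{\Lambda_\epsilon(F_\omega(y),y)}\,d\omega
&\leq\int_{\Gamma_y}\frac{\zeta(x)}{\Lambda_\epsilon(x,y)}\det(\partial^2g_y)\sqrt{\det G}\,d\nu(x)\nonumber\\
&\leq\int_{\Gamma_y}\frac{\zeta(x)}{\alpha(\ell)\sqrt{\det G(x)}}\,d\nu(x).\label{area}
\end{align}

\smallskip\noindent\emph{Step 3: Volume comparison in $y$.} Integrate \eqref{area} with respect to $d\nu(y)$, and reverse the order of integration. For fixed $x$, the condition $x\in\Gamma_y$ confines $\partial\rho_y(x)$ to the closed ball of radius $\delta$ about $-\partial(f+\delta\rho_z)(x)$. So Proposition \ref{log map} gives
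\[
\fint_{|\omega|\leq\delta}\int\frac{\zeta(F_\omega(y))}{\Lambda_\epsilon(F_\omega(y),y)}\,d\nu(y)\,d\omega\leq\int\zeta\,d\nu.
\]
For each small $\delta$, choose an $\omega$ for which the inner integral is at most $\int\zeta\,d\nu$, and call the corresponding map $F^\delta$.

As $\delta\to0$, we have $F^\delta(y)\to F(y)$ whenever $f+\rho_y$ has a unique minimum point. By (F6), $(F^\delta)_*\m\leq C\m$ with $C$ independent of $\delta$. Lemma \ref{lusin}, applied to $\zeta$ and to $\tr\hess f$, shows that the integrands converge almost everywhere along a subsequence. Fatou's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Part 4 of Theorem \ref{synth thm}]
Put $K':=(b-1)\kappa$. Let $\mu_0$ and $\mu_1$ have bounded supports and bounded $\m$-densities, and use the notation of Proposition \ref{jacobian}. For almost every $\gamma$, the formula
\[
J(t):=\varrho_{1/2}(\gamma_{1/2})^{-1/b}\exp\Big(\frac1b\int_{1/2}^tH_\tau(\gamma)\,d\tau\Big)
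\]
defines a positive, locally absolutely continuous function on $(0,1)$. For each $t$ we have $J(t)=\varrho_t(\gamma_t)^{-1/b}$ almost surely.

Let $0<s<s+h<1$, where $h\Lip\phi<\ell_0/2$, and apply Proposition \ref{abp} to $f=h\phi_s$. Since $\phi_{s+h}=Q_h\phi_s$, we have $F(\gamma_{s+h})=\gamma_s$ almost surely. Given a Borel set $\Gamma$ of geodesics of the plan, take $\zeta=\varrho_s\mathbf 1_{e_s(\Gamma)}$. Then \eqref{abp inequality} implies
\[
\int_\Gamma\frac{\varrho_s(\gamma_s)}{\varrho_{s+h}(\gamma_{s+h})\,\Lambda(\gamma_s,\gamma_{s+h})}\,d\Pi\leq\Pi(\Gamma).
\]
As $\Gamma$ is arbitrary, the integrand is at most $1$ almost surely. Recall that $H_s=bJ'(s)/J(s)$. By Fubini's theorem, for almost every $\gamma$, all small rational $h$, and almost every $s$,
\[
J(s+h)\leq\alpha(h|\dot\gamma|)^{1/b}\Big(\frac{\beta(h|\dot\gamma|)}bJ(s)+hJ'(s)\Big).
\]
Now $\alpha(\ell)=1-\frac16K'\ell^2+O(\ell^4)$ and $\beta(\ell)=b-\frac13K'\ell^2+O(\ell^4)$, so
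\[
\frac{J(s+h)-J(s)-hJ'(s)}{h^2/2}\leq-\frac{K'|\dot\gamma|^2}bJ(s)+Ch\big(J(s)+|J'(s)|\big).
\]
Letting $h\to0$, we obtain the distributional inequality
\begin{equation}\label{concave}
J''+\frac{K'|\dot\gamma|^2}b\,J\leq0\quad\text{on }(0,1).
\end{equation}

In particular, $J$ has limits at $0$ and $1$. Part 2 of Proposition \ref{jacobian}, applied to $\Pi$ and to its time reversal, shows that these limits are at least $\varrho_0(\gamma_0)^{-1/b}$ and $\varrho_1(\gamma_1)^{-1/b}$. By \eqref{concave} and the Sturm comparison theorem,
\begin{equation}\label{cd}
\varrho_t(\gamma_t)^{-1/b}\geq\sigma^{(1-t)}_{K',b}(|\dot\gamma|)\,\varrho_0(\gamma_0)^{-1/b}+\sigma^{(t)}_{K',b}(|\dot\gamma|)\,\varrho_1(\gamma_1)^{-1/b}
\end{equation}
almost surely. Here $t\mapsto\sigma^{(t)}_{K',b}(|\dot\gamma|)$ solves the equality case of \eqref{concave} with boundary values $0$ and $1$.

The assumption that the densities are bounded can be removed. Indeed, if $\mu_0$ and $\mu_1$ are merely absolutely continuous, then every $e_t$ is still essentially injective (\cite{GRS}), and we can split $\Pi$ into countably many plans whose endpoint densities are bounded. The measure $\nu$ is locally finite by Proposition \ref{log map}. Thus \eqref{cd} says that $(X,\dd,\nu)$ satisfies the condition $\CD^*(K',b)$ of Bacher and Sturm \cite{BaS}. Since $X$ is non-branching, it satisfies $\CD(K',b)$ by \cite{CM,Li}.

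Consequently $\nu$, like $\m$, is locally doubling and has a local Poincar\'e inequality. By \cite{Che}, Lipschitz functions are dense in $W^{1,2}(\nu)$, and for both measures $|\nabla f|$ is the pointwise Lipschitz constant of such a function. As $\m$ and $\nu$ have the same null sets, the pointwise parallelogram law for $|\nabla f|^2$ carries over from $\m$ to $\nu$. Hence $(X,\dd,\nu)$ is an $\RCD(K',b)$ space.

Finally, by \cite{BGHZ}, if the measure of an $\RCD(K',b)$ space is absolutely continuous with respect to $\cH^b$, then it is a constant multiple of $\cH^b$. Since $\nu=\cH^b|_{X^*}$, we conclude that $\nu=\cH^b$.
\end{proof}

\begin{proof}[Proof of Part 1 of Theorem \ref{main}]
The manifolds have $\ric\geq(n-1)\kappa$. Along a subsequence their renormalized volume measures converge to a measure $\m$, and $(X,\dd,\m)$ is an $\RCD((n-1)\kappa,n)$ space. By Parts 1 and 2 of Theorem \ref{synth thm} it satisfies $\Rk$, and Part 4 gives the first assertion.

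Now let $\Omega\subset X$ be an open set that is a smooth Riemannian manifold. If $f$ and $g$ have Hessians almost everywhere, then \eqref{leibniz} gives
\[
\hess f(\nabla g,\nabla g)=\big\langle\nabla g,\nabla\inn{\nabla f,\nabla g}\big\rangle-\tfrac12\big\langle\nabla f,\nabla|\nabla g|^2\big\rangle
\]
almost everywhere on any open subset of $\Omega$ on which both are smooth. The right side does not depend on $\m$. Take $f=\md\circ\dd_p$ near a point $p\in\Omega$, and let $g$ run through the rational combinations of $b$ functions $\rho_q$ that form coordinates near $p$. It follows that the Hessian in Proposition \ref{pointwise} is the classical one near $p$. By continuity, the bound of that proposition holds at every point near $p$. As in the proof of Part 1 of Theorem \ref{synth thm}, this gives $\ric_k\geq k\kappa$ at $p$.
\end{proof}

To obtain Corollary \ref{structure}, note that Parts 1 and 2 hold for every noncollapsed $\RCD((b-1)\kappa,b)$ space by De Philippis and Gigli \cite{DG}. Part 3 holds for such spaces by the Reifenberg theorem of \cite{CC}, as shown by Kapovitch and Mondino \cite{KapM}.

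\end{document}
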